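\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Isogenies and division fields beyond the CM barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
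An elliptic curve with complex multiplication can acquire all of its $p$-isogenies over a number field of degree about $p$, and all of its $N$-torsion over a field of degree about $N^2$. We prove that a curve of bounded height without complex multiplication needs degree at least $p^{2-\eps}$ and $N^{5/2-\eps}$ respectively, with no restriction on its field of moduli. We deduce that a non-CM curve with integral $j$-invariant, of any height, has full $N$-torsion in degree $d$ only if $N^2\ll d$. This is false for CM curves. The proofs carry Dobrowolski's method over to modular curves, with the Eichler--Shimura congruence in place of Fermat's little theorem. All results are unconditional and effective.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field of degree $d$, let $E/k$ be an elliptic curve, and write $h(E)$ for the absolute logarithmic Weil height of $j(E)$. The torsion of $E(k)$ is bounded in terms of $d$ by Merel \cite{Merel}. The prime degrees of rational isogenies were determined for $k=\Q$ by Mazur \cite{Mazur} and studied for general $k$ by Momose \cite{Momose}, whose classification was made algorithmic by Banwait and Derickx \cite{BD}. For fixed $d$, the relation between the remaining uniformity questions and the Bombieri--Lang conjecture is studied in \cite{BL}; a proof of that conjecture has been announced (as reported in \cite{LH}). Here we are concerned with growth in $d$, on which statements for a fixed degree give no information.

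One expects the most extreme level structures in large degree to come from complex multiplication (CM). For CM curves the growth of torsion is understood.

\begin{theorem}[Breuer \cite{Breuer}, Clark and Pollack \cite{CP}]\label{thm:CM}
If $E$ has CM and $d\ge 3$, then $\#E(k)_{\mathrm{tors}}\ll d\log\log d$. For infinitely many $N$ there is a CM curve with $E[N]\subseteq E(k)$ and $N^2\gg d\log\log d$.
\end{theorem}

For other curves one has the following, the first case being due to Masser (see also David \cite{David}).

\begin{theorem}[Masser \cite{Masser}, Hindry and Silverman \cite{HS}]\label{thm:MHS}
If $h(E)$ is bounded, or if $j(E)$ is integral, then $\#E(k)_{\mathrm{tors}}\ll d\log 2d$.
\end{theorem}

Thus $E[N]\subseteq E(k)$ forces $d\gg N^2/\log N$. The proofs apply equally to CM curves, so they cannot give an exponent larger than $2$. We call this the \emph{CM barrier}. Without CM the expected exponent is $4$. Effective forms of Serre's open image theorem \cite{Lombardo} approach it when the degree of $j(E)$ is a very small power of $N$. They give nothing when $\Q(j(E))$ is itself large, for instance when it equals $k$.

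Our first result passes the CM barrier with no condition on $\Q(j(E))$.

\begin{theorem}\label{thm:division}
For every $\eps>0$ there is $c(\eps)>0$ with the following property. If $E$ is a non-CM elliptic curve over a number field $k$ of degree $d$, and $E[N]\subseteq E(k)$, then
\[ d\ \ge\ c(\eps)\,N^{5/2-\eps}\,e^{-2h(E)}. \]
\end{theorem}

Equivalently, for every non-CM curve $E/k$ the mod-$N$ Galois image has index $O_\eps(d\,N^{3/2+\eps}e^{2h(E)})$ in $\mathrm{GL}_2(\Z/N\Z)$.

Next we consider isogenies. If $E$ has three $k$-rational subgroups of prime order $p$, then Galois acts on $E[p]$ by scalars. All $p+1$ isogenies of degree $p$ are then rational, and they are of Momose Type 2 in the terminology of \cite{BD}. A curve over $\Q$ with CM attains this over a field of degree at most $2(p+1)$ for all large $p$. For non-CM curves of bounded height the period theorem gives $d\gg p^{3/2}/\log p$ (Lemma \ref{lem:period} below). We improve this as follows.

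\begin{theorem}\label{thm:isogeny}
For every $\eps>0$ there are $\kappa(\eps)>0$ and $p_0(\eps)$ with the following property. Let $p\ge p_0(\eps)$ be prime, and let $E$ be a non-CM elliptic curve over a number field $k$ of degree $d$, with $h(E)\le\kappa(\eps)\log p$. If $E$ has three distinct $k$-rational subgroups of order $p$, then $d\ge p^{2-\eps}$.
\end{theorem}

Theorem \ref{thm:division} has a consequence in which the height does not appear.

\begin{theorem}\label{thm:integral}
For every $\eps>0$ there is $C(\eps)$ with the following property. Let $E$ be a non-CM elliptic curve over a number field $k$ of degree $d$, and let $s$ be the number of primes of $k$ at which $j(E)$ is not integral. If $E(k)$ contains $\Z/m\Z\times\Z/N\Z$, where $m\mid N$ and $m\ge N^{1/2+\eps}$, then
\[ mN\ \le\ C(\eps)\,(d+s). \]
\end{theorem}

In particular, the conjectured bound $O(d\log\log d)$ for torsion (see \cite{CP2}) holds for groups of this shape on all curves with integral $j$-invariant. Among these, only CM curves can attain that order of growth.

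These results fall short of what is expected in three ways. The exponents in Theorems \ref{thm:division} and \ref{thm:isogeny} should be $4$ and $3$. There should be no dependence on the height in either. Finally, the method gives nothing new for a single torsion point or a single isogeny.

The idea of the proofs comes from Dobrowolski's work on Lehmer's problem \cite{Dob}, which Laurent \cite{Laurent} adapted to CM elliptic curves. There one uses an endomorphism which lifts Frobenius. We use the Hecke correspondence $T_q$ on the modular curve $X(N)$ instead. Let $D$ be a Galois orbit of $n$ points on $X(N)$. By the Eichler--Shimura congruence, $D$ and $T_qD$ meet modulo $q$ with multiplicity at least $n$. In the absence of CM they are disjoint in characteristic zero for most $q$. Combining many primes $q$, we obtain a lower bound for the N\'eron--Tate height of $D$ of roughly $2^{-1/2}n\log(N^4/n)$. A local computation bounds the same height from above by roughly $n(\log N+h(E))$, and the theorems follow by comparing constants. As in Mumford's gap principle \cite{Mumford}, the global input is the positivity of the N\'eron--Tate pairing.

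The paper is organised as follows. Section \ref{sec:prelim} fixes notation and draws two consequences from the period and isogeny theorems. Section \ref{sec:pairing} bounds the height pairing on $X(N)$ uniformly in $N$. Section \ref{sec:frobenius} contains the Frobenius intersections and the weights used to combine them. Theorems \ref{thm:division}, \ref{thm:isogeny} and \ref{thm:integral} are proved in Sections \ref{sec:division}, \ref{sec:isogeny} and \ref{sec:integral} respectively.

\section{Notation and Preliminaries}\label{sec:prelim}

The following notation is in force throughout.
\begin{align*}
N &: \text{an integer, at least $16$}\\
Y(N) &: \text{the curve over $\Q$ classifying pairs $(E,\iota)$, with $\iota:(\Z/N\Z)^2\xrightarrow{\sim}E[N]$}\\
X(N) &: \text{its compactification, which has a smooth model over $\Z[1/N]$}\\
\delta &: \text{$\tfrac12\#\mathrm{SL}_2(\Z/N\Z)\asymp N^3$, the degree of $j$ on a geometric component}\\
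h(x) &: \text{the Weil height of $j(x)$, for $x\in Y(N)(\Qbar)$}\\
w_v &: \text{$[F_v:\Q_v]/[F:\Q]$, for a place $v$ of a number field $F$}\\
|\cdot|_v &: \text{the absolute value at $v$ extending the usual one on $\Q$}\\
\dia a &: \text{the automorphism $(E,\iota)\mapsto(E,a\iota)$, for $a\in(\Z/N\Z)^\times$}\\
C_e &: \text{the correspondence $(E,\iota)\mapsto\textstyle\sum_C(E/C,\iota\bmod C)$, $C$ cyclic of order $e$}\\
T_q &: \text{$C_q$, for a prime $q$}\\
\omega(m) &: \text{the number of prime factors of $m$.}
\end{align*}
Here $e$ and $q$ are prime to $N$. Sums over $v$ run over the places of a number field over which all the objects involved are defined. Implied constants are absolute unless we say otherwise.

The curve $X(N)$ has $\varphi(N)$ geometric components, which are permuted transitively by Galois. The correspondences above are defined over $\Q$ and commute. We have $\dia{-1}=1$, $C_{ee'}=C_eC_{e'}$ for coprime $e,e'$, and
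\begin{equation}\label{eq:hecke}
T_q^{\,t}=\dia q^{-1}T_q,\qquad T_q^2=C_{q^2}+(q+1)\dia q,
\end{equation}
where $t$ denotes the transpose.

We use the period theorem of Masser and W\"ustholz in the following form.

\begin{theorem}[Gaudron and R\'emond, Th\'eor\`eme 1.3 in \cite{GR}]\label{thm:GR}
Let $(A,L)$ be a polarised abelian surface over a number field $F\subset\C$ of degree $d$, of stable Faltings height $h_F(A)$. Let $\omega$ be a period of $A$ which is not tangent to any proper abelian subvariety. Then
\[ (\deg_LA)^{1/2}\ll d\,\|\omega\|_L^2\,\max\bigl(1,h_F(A),\log(d\|\omega\|_L^2)\bigr). \]
\end{theorem}

The next lemma is a standard application.

\begin{lemma}\label{lem:period}
Let $E$ be a non-CM elliptic curve over a number field $F$ of degree $d$. Let $I$ be the index in $\mathrm{End}(E[N])$ of the subring generated by $\mathrm{Gal}(\overline F/F)$. Then
\[ \sqrt I\ll d\,(h(E)+\log(dN)). \]
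\end{lemma}

\begin{proof}
Embed $F$ in $\C$ and write $E(\C)=\C/(\Z+\Z\tau)$, with $\tau$ in the usual fundamental domain. Then $y=\mathrm{Im}\,\tau\ll 1+d\,h(E)$. The point $(1/N,\tau/N)$ generates a Galois submodule $G\subseteq E^2[N]$ of order $N^4/I$. Put $A=E^2/G$. Multiplication by $N$ on $E^2$ factors through an isogeny $\psi:A\to E^2$ of degree $I$. Identifying tangent spaces by $\psi$, the vector $\omega=(1,\tau)$ is a period of $A$. As $E$ has no CM, it is not tangent to a proper abelian subvariety.

Let $L$ be the pullback of the product polarisation of type $(t,1)$, where $t=\lceil y^2\rceil$. Then $\deg_LA=2tI$ and $\|\omega\|_L^2=(t+|\tau|^2)/y\ll y$. Also $h_F(A)\ll h(E)+\log N$. Now apply Theorem \ref{thm:GR}.
\end{proof}

Fix a non-CM curve $E/\Qbar$. We call a prime \textbf{exceptional} if it divides $N$, or divides the degree of a cyclic isogeny between two Galois conjugates of $E$.

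\begin{lemma}\label{lem:exceptional}
If $h(E)\le2\log N$ and $[\Q(j(E)):\Q]\le N^3$, then
\[ \sum_{q\ \mathrm{exceptional}}\frac{\log q}{q}\ll\log\log N. \]
\end{lemma}

\begin{proof}
The automorphisms $\sigma$ of $\Qbar$ for which $E^\sigma$ is isogenous to $E$ form a group. It contains the stabiliser of $j(E)$ with index at most $N^3$. It is therefore generated by that stabiliser and $O(\log N)$ further elements $\sigma_i$. By the isogeny theorem \cite[Th\'eor\`eme 1.4]{GR}, there are isogenies $E\to E^{\sigma_i}$ of degree $N^{O(1)}$.

Any two isogenous conjugates of $E$ are joined by a composite of conjugates of these isogenies and their duals. Without CM, the degree of the cyclic isogeny between two curves divides the degree of every isogeny between them. Hence there are $O(\log^2N)$ exceptional primes, and Mertens' estimate finishes the proof.
\end{proof}

\section{The height pairing on $X(N)$}\label{sec:pairing}

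Let $Z$ be a geometric component of $X(N)$. To $x\in Z(\Qbar)$ we attach the class of $x-c$ in $\mathrm{Jac}(Z)(\Qbar)\otimes\R$, where $c$ is a cusp of $Z$. By the Manin--Drinfeld theorem this does not depend on $c$. We write $\pair xy$ for the N\'eron--Tate pairing of two such classes, and set $\pair xy=0$ for points on different components. This extends to a positive semi-definite pairing on real divisors, for which the adjoint of a Hecke correspondence is its transpose.

We normalise the pairing so that $\pair AB=-\sum_vw_v(A,B)_v$ for disjoint divisors of degree zero on $Z$. Here $(\cdot,\cdot)_v$ is N\'eron's local symbol, with $(\mathrm{div}f,B)_v=-\log|f(B)|_v$; see \cite{Gross}.

\subsection{Green's functions}
For each place $v$ we choose a probability measure $\nu_v$ on the $v$-adic analytification of $Z$. For $v\mid\infty$ it is the normalised hyperbolic measure. For finite $v$ it is $\delta^{-1}$ times the pullback by $j$ of the Dirac mass at the Gauss point. In this case we use potential theory on Berkovich curves, as developed in \cite{Thuillier}.

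Let $k_v(x,y)$ be the Green's function of $\nu_v$. It is symmetric, it has singularity $-\log|z(x)-z(y)|_v$ in a local parameter $z$, and it has mean zero for $\nu_v$ in each variable. Its bilinear extension is the local symbol on divisors of degree zero supported away from the cusps. At a finite place $v\nmid N$ it is the normalised intersection number on the smooth model, so that $k_v\ge0$.

Summing over a fibre of $j$ gives the Green's function of level one:
\begin{equation}\label{eq:fibre}
\sum_{y\in j^*(t)}k_v(x,y)=-\log|j(x)-t|_v+p_v(j(x))+p_v(t).
\end{equation}
Here $p_v(t)=\log^+|t|_v$ for finite $v$. For $v\mid\infty$, $p_v(j(\tau))$ equals $-\log(|\Delta(\tau)|(\mathrm{Im}\,\tau)^6)$ up to an additive constant, so $p_v(t)\le\log^+|t|_v+O(1)$. Put
\[ h^*(x)=\sum_vw_v\,p_v(j(x))\le h(x)+O(1). \]
The class of $x$ is represented by $x-\delta^{-1}j^*(t)$ for any $t$. Using two general values of $t$, together with \eqref{eq:fibre} and the product formula, we find for distinct non-cuspidal $x,y\in Z(\Qbar)$ that
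\begin{equation}\label{eq:global}
\pair xy=\frac{h^*(x)+h^*(y)}{\delta}-\sum_vw_vk_v(x,y).
\end{equation}
If $j(x)\ne0,1728$, then $j-j(x)$ is a local parameter at $x$. In that case \eqref{eq:global} also holds for $y=x$ (see \cite[\S5]{Gross}), provided $k_v(x,x)$ is replaced by
\[ \rho_v(x)=\lim_{y\to x}\bigl(k_v(x,y)+\log|j(y)-j(x)|_v\bigr). \]

\begin{lemma}\label{lem:green}
There is an absolute constant $C$ such that, for non-cuspidal $x,y$,
\[ k_v(x,y)\ge-\frac C\delta\cdot
\begin{cases}
\log N+\log^+|j(x)|_v+\log^+|j(y)|_v & \text{if } v\mid\infty,\\
\log|N|_v^{-1} & \text{if } v\nmid\infty.
\end{cases} \]
\end{lemma}

\begin{proof}
Suppose $v\mid\infty$. Let $K_t$ be the heat kernel of $\Gamma(N)\backslash\mathbb H$, a surface of area $A=\pi\delta/3$. Then $k_v=2\pi\int_0^\infty(K_t-A^{-1})\,dt$. Comparison with level one gives $K_1(x,x)\ll b_x:=1+\log^+|j(x)|_v$. Selberg's bound $3/16$ for the spectral gap therefore gives
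\[ |K_t(x,y)-A^{-1}|\ll e^{-3t/16}(b_xb_y)^{1/2}\qquad(t\ge1). \]
We use this for $t\ge 6\log(\delta b_xb_y)$, and $K_t\ge0$ for smaller $t$.

Now suppose $v$ is finite. The function $k_v(x,\cdot)$ is superharmonic outside the finite support of $\nu_v$. By the minimum principle in each variable, it suffices to bound $k_v(\zeta,\zeta')$ for $\zeta,\zeta'$ in that support. The point $\zeta$ is the boundary of a component of $\{|j|_v>1\}$, which by Tate's uniformisation is an open disc around a cusp $c$. The function $k_v(\cdot,\zeta')$ is harmonic, hence constant, on this disc. So $k_v(\zeta,\zeta')=k_v(c,\zeta')$.

We express $k_v(c,\cdot)$ through the Siegel functions $g_a$, for $0\ne a\in(\Z/N\Z)^2$ (see \cite{KL}). The cusps correspond to the surjections $\chi:(\Z/N\Z)^2\to\Z/N\Z$, up to sign. The order of $g_a$ at the cusp $\chi$ is $\frac N2B_2(\chi(a)/N)$, where $B_2(u)=\frac1{2\pi^2}\sum_{r\ne0}r^{-2}e^{2\pi iru}$ is the periodic Bernoulli function. Let $\chi$ correspond to $c$, let $\mu$ be the M\"obius function, and set
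\[ e_a=\frac{4\pi^2}{N^3}\sum_{t\ge1,\ (t,N)=1}\frac{\mu(t)}{t^2}\cos\frac{2\pi\,\bar t\,\chi(a)}{N},\qquad t\bar t\equiv1\pmod N. \]
By orthogonality of characters, for every cusp $\chi'$ we have
\[ \sum_{a\in(\Z/N\Z)^2}e_a\,\frac N2B_2\Bigl(\frac{\chi'(a)}N\Bigr)=\sum_{r\ne0,\ r\chi'=\chi}\frac1{r^2}\sum_{t\mid r}\mu(t), \]
which is $1$ if $\chi'=\pm\chi$ and $0$ otherwise. The term $a=0$ does not depend on $\chi'$. Hence $\sum_{a\ne0}e_a\,\mathrm{div}(g_a)=c-\delta^{-1}j^*(\infty)$. On the support of $\nu_v$, the function $k_v(c,\cdot)$ is thus equal to $-\sum_{a\neq 0} e_a\log|g_a|_v$ up to a constant.

The functions $g_a^{12N}$ are integral over $\Z[j]$ and their product is $\pm N^{12N}$. So $\sum_{a\ne0}\bigl|\log|g_a|_v\bigr|=\log|N|_v^{-1}$ wherever $|j|_v\le1$. Since $e_a\ll\delta^{-1}$, the oscillation of $k_v(c,\cdot)$ on the support of $\nu_v$ is $O(\delta^{-1}\log|N|_v^{-1})$. Its mean is zero, and the bound follows.
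\end{proof}

\subsection{Discs on which $j$ can be inverted}
The coefficient of $\log N$ in the height of a point decides our exponents, so we need it exactly. It comes from the next lemma. For $v$ above a prime $\ell\mid N$ put $\gamma_v=|N|_v|\ell|_v^{1/(\ell-1)}$, and for other finite $v$ put $\gamma_v=1$.

\begin{lemma}\label{lem:disc}
Let $x\in Z(\Qbar)$ be non-cuspidal with $j_0=j(x)\ne0,1728$. Then $j$ has an analytic section through $x$ on the disc $|j-j_0|_v<r_v$, where
\[ r_v=\begin{cases}
\min(|j_0|_v,|j_0-1728|_v) & \text{if } v\mid\infty,\\
\gamma_v\,|j_0(j_0-1728)|_v/\max(1,|j_0|_v) & \text{if } v\nmid\infty.
\end{cases} \]
\end{lemma}

\begin{proof}
For $v\mid\infty$ the disc contains no branch point. Let $v$ be finite, and write $\mathsf q$ for the Tate parameter. For all integers $r$ and $i\ge0$ we have
\begin{equation}\label{eq:binom}
\Bigl|\binom{r/N}{i}\Bigr|_v\le\gamma_v^{-i}.
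\end{equation}
If $|j_0|_v>1$, then $|\mathsf q/\mathsf q(x)-1|_v<\gamma_v$ on the disc. So $\mathsf q^{1/N}$ is analytic there by \eqref{eq:binom}, and this gives the section.

Suppose $|j_0|_v\le1$. Let $f$ be regular on $Z$ away from the cusps, with $|f|_v\le1$ on the affinoid $\{|j|_v\le1\}$. Recall that the supremum norm on this affinoid is the largest absolute value of a coefficient in the $\mathsf q$-expansions at the cusps. The functions
\[ f_i=\frac{(j(j-1728))^i}{i!}\,\frac{d^if}{dj^i} \]
are again regular away from the cusps, and $\sum f_iz^i$ is obtained from $f$ by the substitution $j\mapsto j+j(j-1728)z$. As $\mathsf q\in j^{-1}+j^{-2}\Z[[j^{-1}]]$, this substitution multiplies $\mathsf q$ by $1+zu$ for some $u\in\Z((\mathsf q))[[z]]$. So it multiplies $\mathsf q^{r/N}$ by $(1+zu)^{r/N}$. By \eqref{eq:binom} we get $|f_i(x)|_v\le\gamma_v^{-i}$. Thus the Taylor series at $x$ of every function regular away from the cusps converges for $|j-j_0|_v<r_v$, and these series define the section.
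\end{proof}

\begin{proposition}\label{prop:pairing}
Let $x\ne y$ be non-cuspidal points of $Z(\Qbar)$, with $j(x)\ne0,1728$. Then
\begin{align*}
\pair xy&\le-\sum_{v\nmid N\infty}w_vk_v(x,y)+O\Bigl(\frac{h(x)+h(y)+\log N}{\delta}\Bigr),\\
\pair xx&\le\log N+h(x)+O\Bigl(\log\log N+\frac{h(x)}\delta\Bigr).
\end{align*}
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{eq:global} and Lemma \ref{lem:green}.

For the second, let $\phi$ be the section of Lemma \ref{lem:disc}. The function $t\mapsto k_v(x,\phi(t))+\log|t-j_0|_v$ takes the value $\rho_v(x)$ at the centre of the disc. For finite $v$ the disc does not contain the Gauss point, so this function is harmonic. Letting $|t-j_0|_v\to r_v$ and using Lemma \ref{lem:green} gives
\[ \rho_v(x)\ge\log r_v-C\delta^{-1}\log|N|_v^{-1}. \]
For $v\mid\infty$ its Laplacian is $2\pi\phi^*\nu_v$. By the Schwarz--Pick lemma this has density $O(r_v^{-2})$ on the disc of radius $r_v/2$. Averaging over the boundary of that disc gives
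\[ \rho_v(x)\ge\log r_v-O(1+\delta^{-1}\log^+|j_0|_v). \]
Here $r_v\asymp|j_0(j_0-1728)|_v/\max(1,|j_0|_v)$. The product formula now yields
\[ -\sum_vw_v\log r_v=h(x)+\log N+\sum_{\ell\mid N}\frac{\log\ell}{\ell-1}+O(1). \]
The sum over $\ell$ is $O(\log\log N)$, and we conclude by \eqref{eq:global}.
\end{proof}

\section{Frobenius intersections}\label{sec:frobenius}

In this section $E/\Qbar$ is a non-CM curve of height $h\le2\log N$. We let $D$ be a non-empty Galois-stable set of $n\le N^3$ points of $Y(N)(\Qbar)$, all lying over conjugates of $j(E)$. We regard $D$ as a divisor and put $H=\pair DD\ge0$.

For a prime $q\nmid N$ we fix a place $v$ of $\Qbar$ above $q$. Let $A,B$ be disjoint effective divisors defined over $\Q_q$, and let $(A\cdot B)_q$ be the length of the intersection of their closures in $X(N)_{\Z_q}$. Then $\sum_{x\in A,\,y\in B}k_v(x,y)=(A\cdot B)_q\log q$. Similarly, let $\Delta_q\ge0$ be the valuation of the discriminant of the closure of $D$ over $\Z_q$. The sum of $k_v(x,y)$ over ordered pairs of distinct points of $D$ is $\Delta_q\log q$.

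\begin{proposition}\label{prop:orbit}
We have
\begin{equation}\label{eq:upper}
H+\sum_{q\nmid N}\Delta_q\log q\le n\bigl(\log N+h+O(\log\log N)\bigr).
\end{equation}
Let $T=\dia aC_e$ with $e\le N^4$. If $TD$ and $D$ are disjoint, then
\begin{equation}\label{eq:offdiag}
\pair{TD}D\le-\sum_{q\nmid N}(TD\cdot D)_q\log q+O\Bigl(\deg(T)\,\frac{n^2\log^2N}{N^4}\Bigr).
\end{equation}
They are disjoint whenever $e>1$ and $e$ has no exceptional prime factor.
\end{proposition}

\begin{proof}
Each component of $X(N)$ contains $n/\varphi(N)$ points of $D$, and $\varphi(N)\delta\gg N^4/\log N$. An isogeny of degree $e$ changes the Faltings height by at most $\frac12\log e$, so the points of $TD$ have height $O(\log N)$. Both inequalities follow by summing Proposition \ref{prop:pairing} over pairs of points. A common point of $TD$ and $D$ gives a cyclic isogeny of degree $e$ between conjugates of $E$, which proves the last assertion.
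\end{proof}

The next lemma is the analogue of Dobrowolski's congruence. Let $\theta_q$ be the proportion of the points of $D$ which have supersingular reduction at $v$.

\begin{lemma}\label{lem:dob}
Let $q$ be a prime which is not exceptional. Then $(T_qD\cdot D)_q\ge n$. If moreover $\dia qD=D$, then $(T_qD\cdot D)_q\ge2(1-\theta_q)n$.
\end{lemma}

\begin{proof}
Let $A,B$ be as above, with reductions $\bar A,\bar B$ modulo $q$, and suppose $\bar A\ge\bar B$. A local equation for the closure of $A$ then restricts to a multiple of $q$ on the closure of $B$. Therefore
\begin{equation}\label{eq:contain}
\bar A\ge\bar B\quad\Longrightarrow\quad(A\cdot B)_q\ge\deg B.
\end{equation}
Let $F$ be the Frobenius endomorphism of $X(N)_{\F_q}$. By the Eichler--Shimura congruence \cite{DR}, the reduction of $T_qD$ is $F_*\bar D+\dia qF^*\bar D$. As $\bar D$ is defined over $\F_q$, we have $F_*\bar D=\bar D$ and $F^*\bar D=q\bar D$. So \eqref{eq:contain} gives the first claim.

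Let $D^\circ$ consist of the points of $D$ with ordinary or cuspidal reduction. Each of them has a canonical subgroup of order $q$, which reduces to the kernel of Frobenius. This splits $T_qD^\circ$ over $\Q_q$ as $D_1+D_2$, with reductions $F_*\bar D^\circ$ and $\dia qF^*\bar D^\circ$. If $\dia qD=D$, then both reductions contain $\bar D^\circ$, and we apply \eqref{eq:contain} twice.
\end{proof}

To combine these intersections we use weights of the kind familiar from the resonance method \cite{Sound}. Fix $0<\eta<1$, and let $N^{1/2}\le Y\le N^2$. From now on, implied constants and terms $o(1)$, which refer to $N\to\infty$, may depend on $\eta$ and $\eps$. We define
\begin{align*}
\cP &: \text{the non-exceptional primes $q$ with $Y^\eta<q\le Y$}\\
\cM &: \text{the squarefree integers $m\le Y$ with all prime factors in $\cP$, including $1$,}
\end{align*}
and we put
\[ V=\sum_{m\in\cM}\frac1m\ge1,\qquad W=\sum_{m\in\cM}\frac{\log m}m=\sum_{\substack{g\in\cM,\ q\in\cP\\ gq\in\cM}}\frac{\log q}{gq}. \]
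Note that $\omega(m)\le1/\eta$ for $m\in\cM$.

\begin{lemma}\label{lem:weights}
We have $2W\ge V\bigl((1-\eta)\log Y-O(\log\log N)\bigr)$.
\end{lemma}

\begin{proof}
Fix $g\in\cM$. By Mertens' estimate and Lemma \ref{lem:exceptional}, the sum of $(\log q)/q$ over the primes with $gq\in\cM$ is at least $\log(Y/g)-\eta\log Y-O(\log\log N)$. Dividing by $g$ and summing gives $W\ge V\bigl((1-\eta)\log Y-O(\log\log N)\bigr)-W$.
\end{proof}

We also need to know that few ratios of elements of $\cM$ lie in a small subgroup modulo $N$. The product-set argument is of a standard type; compare \cite{BKS}.

\begin{lemma}\label{lem:subgroup}
Let $S\subseteq(\Z/N\Z)^\times$ be a subgroup with $\#S\le N^{1-\eps}$. Let $R$ be the sum of $1/(ab)$ over the pairs $(a,b)\ne(1,1)$ in $\cM^2$ with $a/b\in S$. Then $R=o(1)$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of such pairs with $A/2<a\le A$ and $B/2<b\le B$. By symmetry we may assume that $A\ge B$, and then $A\ge N^{\eta/2}$. Put $r=\lceil2/\eta\rceil$, so that $A^r\ge N$.

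Multiplying $r$ elements of $\mathcal A$ coordinatewise gives a pair $(a',b')$ with $a'\le A^r$, $b'\le B^r$ and $a'\in b'S$. There are at most $2(AB)^r\,\#S/N$ such pairs. By the divisor bound, each arises in $N^{o(1)}$ ways. Hence $\#\mathcal A\le AB\,N^{-\eps/r+o(1)}$. Summing over $O(\log^2N)$ dyadic boxes proves the lemma.
\end{proof}

\section{Division fields}\label{sec:division}

\begin{proof}[Proof of Theorem \ref{thm:division}]
Write $h=h(E)$. Choose $x=(E,\iota)\in Y(N)(k)$, and let $D$ be its orbit under $\mathrm{Gal}(\Qbar/\Q)$, of size $n\le d$. It suffices to derive a contradiction from
\begin{equation}\label{eq:assume}
n\le N^{5/2-\eps}e^{-2h}
\end{equation}
when $N$ is large in terms of $\eps$. This inequality implies $h\le\frac54\log N$, so Section \ref{sec:frobenius} applies.

\emph{Step 1: the stabiliser of $D$.} Let $S$ be the group of $a\in(\Z/N\Z)^\times$ with $\dia aD=D$. For $a\notin S$ the two Galois orbits $\dia aD$ and $D$ are disjoint. The group $S/\{\pm1\}$ acts freely on $D$ and commutes with Galois. So the field of definition $F$ of the set $Sx$ has degree $2n/\#S$.

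The field $F$ contains $j(E)$, and its absolute Galois group acts by scalars on the $N$-torsion of a model of $E$ over $F$. Lemma \ref{lem:period} with $I=N^3$ gives $N^{3/2}\ll[F:\Q]\log N$. By \eqref{eq:assume},
\[ \#S\ll nN^{-3/2}\log N\le N^{1-\eps}\log N. \]
Thus Lemma \ref{lem:subgroup} applies to $S$, with $\eps/2$ in place of $\eps$.

\emph{Step 2: the operator.} Take $\eta=1/100$ and $Y=N^{3/4}e^h$. Put
\[ U_q=\frac{T_q+T_q^{\,t}}{\sqrt2},\qquad U_m=\prod_{q\mid m}U_q,\qquad A=\sum_{m\in\cM}\frac{U_m}m. \]
The operator $A$ is self-adjoint, so $\pair{A^2D}D\ge0$. Its degree is $O(Y)$. We have
\[ A^2=\sum_{g,m_1,m_2}\frac{U_g^2\,U_{m_1m_2}}{g^2m_1m_2}, \]
summed over pairwise coprime $g,m_1,m_2$ with $gm_1,gm_2\in\cM$. By \eqref{eq:hecke},
\[ U_q^2=(q+1)\Bigl(1+\frac{\dia q+\dia q^{-1}}2\Bigr)+\frac{(1+\dia q^{-1})^2}2\,C_{q^2}. \]
This expands $A^2$ as a non-negative combination of operators $\dia aC_e$, where $e\le Y^2$ and all prime factors of $e$ lie in $\cP$. The constant term of $U_g^2/g^2$ in this expansion is
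\[ \beta(g)=\prod_{q\mid g}\frac{q+1}{q^2},\qquad\text{and}\qquad\frac1g\le\beta(g)\le\frac{1+o(1)}g. \]

\emph{Step 3: estimating the terms.} Each operator with $e=1$ and $a\in S$ pairs to $H$. These operators come from $m_1=m_2=1$. They are either constant terms, or of the form $\dia{a/b}$ with $1<ab\mid g$ and coefficient at most $\beta(g)$. Their total coefficient is therefore at most $(1+o(1))V(1+R)$. By Step 1 this is $(1+o(1))V$.

To every other term we may apply \eqref{eq:offdiag}. By \eqref{eq:assume} the errors add up to
\[ O\bigl(Y^2n^2N^{-4}\log^2N\bigr)=O\bigl(nN^{-\eps}\log^2N\bigr)=o(n). \]
All intersection numbers are non-negative, and we discard most of them. We keep only those where $m_1m_2$ is a prime $q$ and the constant term of $U_g^2$ is taken. These terms make up the operator $2\sum_{gq\in\cM}\beta(g)U_q/q$. We have $\pair{U_qD}D=\sqrt2\,\pair{T_qD}D$, and $(T_qD\cdot D)_q\ge n$ by Lemma \ref{lem:dob}. So they contribute at most $-2\sqrt2\,nW$, apart from the errors already counted. Altogether,
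\[ 0\le\pair{A^2D}D\le(1+o(1))VH-2\sqrt2\,nW+o(n). \]

\emph{Step 4: comparing constants.} By Lemma \ref{lem:weights} this gives
\[ \frac Hn\ge(1-o(1))\sqrt2\,(1-\eta)\log Y\ge(1-o(1))\cdot1.4\,\Bigl(\frac34\log N+h\Bigr). \]
On the other hand, \eqref{eq:upper} gives $H/n\le(1+o(1))\log N+h$. Since $1.4\cdot\frac34=1.05>1$, this is a contradiction for large $N$.
\end{proof}

\section{Curves with three isogenies of degree $p$}\label{sec:isogeny}

Here $D$ will be stable under all the operators $\dia a$, so $T_q$ and $T_q^{\,t}$ act on it in the same way. The gain now comes from the factor $2$ in Lemma \ref{lem:dob}, and we must show that supersingular reduction is rare.

\begin{proof}[Proof of Theorem \ref{thm:isogeny}]
Take $N=p$. We may assume $\eps\le1$. Suppose that $d<p^{2-\eps}$ and $h=h(E)\le\kappa\log p$, where $\kappa\le1$ will be chosen at the end and $p$ is large.

Choose $x=(E,\iota)\in Y(p)(\Qbar)$, and let $D$ be the set of all Galois conjugates of the points $\dia ax$. Since $\mathrm{Gal}(\overline k/k)$ acts on $E[p]$ by scalars, the size of $D$ satisfies $n\le d(p-1)/2\le p^{3-\eps}$. Thus Section \ref{sec:frobenius} applies. We take $\eta=\eps/100$ and $Y=p^{1/2+\eps/4}$.

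\emph{Step 1: the field of moduli is large.} Put $d_0=[\Q(j(E)):\Q]$. Let $G\subseteq\mathrm{PGL}_2(\F_p)$ be the projective Galois image of a model of $E$ over $\Q(j(E))$. Then $d_0\,\#G\le d$, so $G$ does not contain $\mathrm{PSL}_2(\F_p)$.

Over the fixed field of a cyclic subgroup of $G$, Galois generates a commutative subring of $\mathrm{End}(E[p])$, which has index at least $p^2$. By Lemma \ref{lem:period}, such a field has degree $\gg p/\log p$. If $p$ divided $\#G$, we would obtain one of degree at most $d/p<p^{1-\eps}$, which is impossible. So $\#G$ is prime to $p$, and by Dickson's classification $G$ has a cyclic subgroup of index at most $60$. Hence $d_0\gg p/\log p$, and in particular $d_0\ge Y$.

\emph{Step 2: supersingular reduction.} We claim that
\begin{equation}\label{eq:ss}
\sum_{q\in\cP}\theta_q\frac{\log q}q=O\bigl(\sqrt{(h+1)\log p}\bigr),
\end{equation}
with an absolute implied constant. The fibres of $D$ over the $d_0$ conjugates of $j(E)$ all have the same size. View these conjugates in $\Qbar_q$. Let $\theta'_q$ be the proportion of them which are ramified over $\Q_q$, and $\theta''_q$ the proportion which are unramified with supersingular reduction. Then $\theta_q\le\theta_q'+\theta_q''$.

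A ramified extension of $\Q_q$ has discriminant exponent at least half its degree. Hence $\Delta_q\ge\theta'_qn/2$. Since $H\ge0$, \eqref{eq:upper} gives $\sum_{q\ne p}\theta_q'\log q\ll\log p$. As $q>Y^\eta$ on $\cP$, the contribution of the $\theta_q'$ to \eqref{eq:ss} is $o(1)$.

There are at most $q$ supersingular invariants modulo $q$. By Cauchy--Schwarz, at least $(\theta_q''d_0)^2/q-d_0$ ordered pairs of distinct unramified conjugates are congruent modulo $q$. Apply the product formula to the product of the differences of all the conjugates. This gives
\[ \sum_{q\in\cP}\Bigl(\frac{(\theta''_qd_0)^2}q-d_0\Bigr)\log q\le d_0^2\,(2h+\log2). \]
As $d_0\ge Y$, we get $\sum_{q\in\cP}(\theta_q'')^2(\log q)/q\ll h+1$. A second use of Cauchy--Schwarz proves \eqref{eq:ss}.

\emph{Step 3: comparing constants.} Put $A=\sum_{m\in\cM}C_m/m$. The operators $\dia a$ fix $D$ and its Hecke translates. On these divisors $A$ is therefore self-adjoint, and $T_q^2=q+1+C_{q^2}$. We expand $\pair{A^2D}D\ge0$ as in Section \ref{sec:division}.

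The terms with $e=1$ contribute $(1+o(1))VH$. The errors from \eqref{eq:offdiag} add up to $O(Y^2n^2p^{-4}\log^2p)=o(n)$. We keep the intersection numbers only for the terms $2\sum_{gq\in\cM}\beta(g)T_q/q$, and use the second part of Lemma \ref{lem:dob}. The result is
\[ 0\le(1+o(1))VH-4n\Bigl(W-V\sum_{q\in\cP}\theta_q\frac{\log q}q\Bigr)+o(n). \]
We have $2(1-\eta)\log Y\ge(1+\eps/3)\log p$. Lemma \ref{lem:weights} and \eqref{eq:ss} therefore give
\[ \frac Hn\ge\Bigl(1+\frac\eps3-C\sqrt\kappa-o(1)\Bigr)\log p \]
for an absolute constant $C$. But \eqref{eq:upper} gives $H/n\le(1+\kappa+o(1))\log p$. This is a contradiction for large $p$ once $\kappa+C\sqrt\kappa<\eps/3$.
\end{proof}

\section{Integral $j$-invariants}\label{sec:integral}

To remove the height from Theorem \ref{thm:division}, we show that a large torsion subgroup forces the height to be small. The following is a weighted form of the averaging argument of Hindry and Silverman \cite{HS}. The smoothing at the infinite places is due to Elkies (see \cite[Ch.~VI]{Lang}).

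\begin{lemma}\label{lem:runge}
There is an absolute constant $C_1$ with the following property. Let $E/k$, $d$ and $s$ be as in Theorem \ref{thm:integral}, and let $G\subseteq E(k)$ be a finite subgroup of order $M\ge C_1(d+s)$. Then
\[ h(E)\le C_1+C_1\,\frac{d+s}M\,\log M. \]
\end{lemma}

\begin{proof}
Let $\lambda_v$ be the N\'eron local heights, normalised to be invariant under field extension as in \cite[Ch.~VI]{Silverman}. For $P\in G\setminus\{0\}$ we have $\sum_vw_v\lambda_v(P)=0$. Let $\Sigma$ consist of the infinite places of $k$ and the places where $j(E)$ is not integral, and put $t=\#\Sigma\le d+s$. Outside $\Sigma$ we have $\lambda_v\ge0$.

For $v\in\Sigma$ write $E(\overline k_v)=\overline k_v^\times/\mathsf q_v^\Z$. At an infinite place we take $\mathsf q_v=e^{2\pi i\tau}$ with $\tau$ in the fundamental domain. Put $\ell_v=-\log|\mathsf q_v|_v$, so that $\sum_{v\in\Sigma}w_v\ell_v\ge h(E)-O(1)$. The map $u\mapsto\log|u|_v/\log|\mathsf q_v|_v$ defines a homomorphism $\chi_v:E(\overline k_v)\to\R/\Z$. Define
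\[ \Phi(P)=1+\frac1t\sum_{v\in\Sigma}\cos2\pi\chi_v(P)\qquad(P\in G). \]
Then $0\le\Phi\le2$, and $\Phi$ is a non-negative combination of characters of $G$. Thus $\sum_{P\in G}\Phi(P)\chi(P)\ge0$ for every character $\chi$, and for $\chi=e^{\pm2\pi i\chi_v}$ this sum is at least $M/(2t)$.

At a finite place of $\Sigma$ we have $\lambda_v(P)\ge\frac12\ell_vB_2(\chi_v(P))$. The Fourier series of $B_2$ has non-negative coefficients. Removing the term $P=0$, we obtain
\[ \sum_{P\ne0}\Phi(P)\lambda_v(P)\ge\frac{\ell_v}2\Bigl(\frac M{2\pi^2t}-\frac13\Bigr). \]

At an infinite place, give $E(\C)$ the flat metric of area one, and let $|\chi|$ be the length of the dual vector of a character $\chi$. The heat kernel $\Theta_u=\sum_\chi e^{-\pi u|\chi|^2}\chi$ is positive, and $\lambda_v=\frac12\int_0^\infty(\Theta_u-1)\,du$. Hence $\lambda_v\ge\lambda^\flat-1/(2M)$, where
\[ \lambda^\flat=\sum_{\chi\ne1}\frac{e^{-\pi|\chi|^2/M}}{2\pi|\chi|^2}\,\chi. \]
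Summing over the dual lattice gives $\lambda^\flat(0)\ll\ell_v+\log M$. The character $e^{2\pi i\chi_v}$ has squared length $2\pi/\ell_v$, so its coefficient in $\lambda^\flat$ is $\gg\ell_v$. There are thus absolute constants $c,C>0$ such that
\[ \sum_{P\ne0}\Phi(P)\lambda_v(P)\ge\ell_v\Bigl(\frac{cM}t-C\Bigr)-C\log M. \]

Summing over all places, and adjusting $c$ and $C$, we find
\[ \Bigl(\frac{cM}t-C\Bigr)\sum_{v\in\Sigma}w_v\ell_v\le C\log M. \]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Put $M=mN$, and suppose that $M\ge C(d+s)$, where $C$ is large in terms of $\eps$. Since $M\le N^2$, Lemma \ref{lem:runge} gives $h(E)\le C_1+\frac\eps8\log N$.

There is a basis $e_1,e_2$ of $E[N]$ such that $e_1$ and $(N/m)e_2$ are $k$-rational. Galois therefore moves $e_2$ by elements of $E[N/m]$, and $[k(E[N]):k]\le(N/m)^2$. Theorem \ref{thm:division}, applied over $k(E[N])$ with $\eps/4$ in place of $\eps$, gives
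\[ d\,(N/m)^2\ge c'\,N^{5/2-\eps/2}, \]
where $c'>0$ depends only on $\eps$. Since $m\ge N^{1/2+\eps}$, it follows that
\[ d\ge c'\,m^2N^{1/2-\eps/2}\ge c'\,M. \]
This contradicts $M\ge Cd$ as soon as $C>1/c'$.
\end{proof}

\end{document}
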